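\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\oB}{\bar{B}}
\newcommand{\oG}{\bar{G}}
\newcommand{\oO}{\bar{O}}
\newcommand{\oP}{\bar{P}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ft}{{\mathfrak t}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
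\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title[Resolutions of orbit closures]
{Resolutions of orbit closures via degenerations of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety, log homogeneous under a
connected reductive group, over an algebraically closed field of
arbitrary characteristic. We show that the closure of every orbit of a
Borel subgroup in $X$ has an equivariant resolution of singularities
with normal crossing boundary. For the wonderful completion of an
adjoint group, or of a symmetric space in characteristic not $2$, we
obtain resolutions that are isomorphisms over the whole smooth locus.
These come from a general criterion on the weights of tangent spaces,
which also applies to nilpotent orbits and to Dynkin quivers.
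\end{abstract}

\maketitle

\section*{Introduction}

Consider the wonderful completion $\oG$ of an adjoint semisimple group
$G$, see \cite{DP}, \cite{St}. Brion \cite{B1} proved that $\oG$
parametrizes the degenerations of the diagonal of any flag variety
$G/P$ on which $G$ acts faithfully. The base of this family is smooth,
but its total space is singular as a rule: it is a bundle whose fiber
is the closure $\oP$ of $P$ in $\oG$. Brion and Polo \cite{BP} studied
the closures in $\oG$ of the double cosets of a Borel subgroup $B$, the
``large Schubert varieties'', and asked for an equivariant
desingularization of $\oB$. The lack of desingularizations of large
Schubert varieties was noted again by Brion and Thomsen \cite{BT}. In
characteristic zero their existence follows from the equivariant form
of Hironaka's theorem. In positive characteristic, general resolution
theorems are available in dimension at most three \cite{CP}.

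\medskip

In this article, we solve this problem in all characteristics, for a
much larger class of orbit closures. Let $G$ be a connected reductive
group acting on a smooth projective variety $X$, and preserving a
simple normal crossing divisor $D$. Following \cite{B2}, we say that
$X$ is {\it log homogeneous} if the Lie algebra of $G$ generates the
logarithmic tangent bundle $T_X(-\log D)$. Examples are flag varieties,
smooth projective toric varieties, and smooth projective toroidal
embeddings of reductive groups. In characteristic zero, every smooth
projective toroidal spherical variety is log homogeneous. We show that
{\it the closure of any $B$-orbit in a log homogeneous variety has a
projective $B$-equivariant resolution, which is an isomorphism over the
orbit and has simple normal crossing boundary} (Theorem \ref{main}).

\medskip

Hironaka's theorem gives more, since it leaves the smooth locus
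untouched. We obtain this strong form under an infinitesimal condition.
Let a linear algebraic group $H$ act on a variety $X$. Call a point $x$
{\it conical} if some one-parameter subgroup of its isotropy group has
non-negative weights in the kernel of $\fh\to T_xX$, and negative
weights in the cokernel. Then {\it $X$ has a strong equivariant
resolution as soon as its singular points are conical} (Theorem
\ref{strong}). This applies to all orbit closures of parabolic subgroups
in wonderful group completions, and in wonderful symmetric varieties in
characteristic not $2$ (Theorem \ref{wonderful}). In particular, it
resolves Brion's family and each of its fibers. It also applies to orbit
closures of symmetric subgroups in flag varieties in characteristic not
$2$, to nilpotent orbit closures under the standard hypotheses, and to
orbit closures for Dynkin quivers.

\medskip

The classical resolutions of orbit closures are homogeneous or iterated
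fiber bundles. Such are those of Bott--Samelson and Demazure for Schubert
varieties, of Hesselink \cite{He} for nilpotent orbits, and of Reineke
\cite{Re} for quivers. They usually modify the smooth locus. For
spherical varieties, the Bott--Samelson construction has to start from a
minimal orbit closure, which may be singular, as $\oB$ is. Moreover, it
need not be birational.

\medskip

We use instead the degeneration of the diagonal of $X$ along a
one-parameter subgroup. Near a fixed point, the first projection of this
family is a weighted blow-up of the attracting cell. The second
projection identifies the singularities of that blow-up with
singularities that occur outside the cell. So the cells can be removed
one at a time. The process ends with toric singularities and quotients by
finite diagonalizable groups, which are resolved by theorems of
Nizio\l{} \cite{Ni} and Bergh \cite{Be}.

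\medskip

Several earlier ideas enter here. The space that we construct is an
algebraic version of the space of broken trajectories in Morse theory;
compare Thaddeus' construction of complete collineations \cite{Th}. Its
building block is the interpolation space of Drinfeld \cite{Dr}. The
relation between cells and Borel orbits is due to Brion and Luna
\cite{BL}. MacPherson and Procesi \cite{MP} blew up, in increasing order,
the strata of stratifications that are transversally ordinary cones;
Theorem \ref{strong} is a weighted counterpart of their construction.
Contracting slices for Borel orbits in symmetric spaces and in $\oG$ were
constructed in \cite{MS} and \cite{Sp2}. Our additional sign condition on
the kernel ensures that their weight filtrations glue along the orbit.
Weighted blow-ups followed by destackification were used in
characteristic zero in \cite{ATW}, and we present them as torus
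quotients, as in \cite{Wl}.

\medskip

Our results have two limitations. They do not cover spherical varieties
with inseparable behaviour, such as quotients by non-reduced parabolic
subgroup schemes. And we do not know whether the resolution in Theorem
\ref{main} can always be chosen to be strong. We also do not address the
question, raised in \cite{B1}, of the smoothness of the Hilbert scheme
completions of $G^m/G$ for $m\geq 3$.

\medskip

The article has four sections. Section 1 reduces the construction of
resolutions to that of certain smooth schemes with torus actions. Section
2 contains the proof of Theorem \ref{main}, and Section 3 that of Theorem
\ref{strong}; these two sections are independent. The applications to
wonderful completions, and further examples, are given in Section 4.

\medskip

Our general references are \cite{Sp1} for algebraic groups, and
\cite{Ka1}, \cite{Ka2} for logarithmic structures.

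\section{Resolutions via torus quotients}

We work over an algebraically closed field $k$. Schemes are separated and
of finite type over $k$, and points are closed points. A variety is a
reduced scheme. Algebraic groups are smooth and affine, and their Lie
algebras are denoted by gothic letters. By an $H$-{\it variety} we mean a
locally closed $H$-stable subvariety of the projectivization of a finite
dimensional $H$-module.

Let $Z$ be a nowhere dense closed subset of a variety $X$, containing the
singular locus. A {\it resolution of} $(X,Z)$ is a projective morphism
$f:\tilde X\to X$ such that $\tilde X$ is smooth, $f$ is an isomorphism
over $X-Z$, and $f^{-1}(Z)$ is the support of a simple normal crossing
divisor. If $Z$ is the singular locus, we call $f$ a {\it strong
resolution} of $X$.

Let $X$ be quasi-projective. A {\it tower} over $X$ is a scheme $Y$ on
which a torus $S$ acts with finite isotropy groups, together with
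morphisms
$$
Y\xrightarrow{\ q\ }Y/S\longrightarrow X
$$
such that $q$ is affine and invariant, $\cO_{Y/S}=(q_*\cO_Y)^S$, and
$Y/S$ is projective over $X$. For example, $X$ is a tower for the trivial
torus. If $\cA=\bigoplus_{n\geq 0}\cA_n$ is a graded $\cO_Y$-algebra, we
denote by $\Spec^+\cA$ the complement in $\Spec\cA$ of the zero set of
$\cA_{>0}$.

\begin{lemma}\label{tower}
Let $Y$ be a tower with torus $S$, and let $\cA$ be a finitely generated,
$S$-linearized graded $\cO_Y$-algebra with $\cA_0$ coherent. Then
$\Spec^+\cA$ is a tower with torus $S\times\Gm$. Moreover, any $S$-scheme
that is finite over $Y$, or is the blow-up of an $S$-stable ideal of
$\cO_Y$, is a tower with torus $S$.
\end{lemma}

\begin{proof}
We argue over an affine open subset of $Y/S$, where $\cA$ is given by a
graded algebra $A$. All $S$-orbits in $\Spec A$ have the same dimension,
so they are closed. The orbit of a point $y\in\Spec^+A$ is disjoint from
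the zero set of $A_{>0}$. Thus $f(y)\neq 0$ for some $f\in A_n^S$ with
$n>0$. It follows that $y$ has finite isotropy group in $S\times\Gm$, and
that $\Spec^+A$ is covered by the $\Spec A_f$ for such $f$. So the
required quotient is ${\rm Proj}\,(q_*\cA)^S$, which is projective over
$Y/S$.

The last assertion follows by taking for $\cA$ a polynomial ring in one
variable over a finite $\cO_Y$-algebra, or a Rees algebra, and dividing
by the free action of $\Gm$.
\end{proof}

We shall use this for filtrations by ideals
$\cO_Y=\cI_0\supseteq\cI_1\supseteq\cdots$ such that
$$
\cA=\bigoplus_{n\geq 0}\cI_n s^{-n}
$$
is a finitely generated subalgebra of $\cO_Y[s,s^{-1}]$. We call
$\Spec^+\cA$ the {\it weighted blow-up} of the filtration. Inverting a
homogeneous element of positive degree gives the same result in $\cA$ and
in
$$
\cA[s]=\bigoplus_{n\in\mZ}\cI_ns^{-n}
\qquad(\cI_n=\cO_Y\text{ for }n\leq 0).
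$$
Thus the weighted blow-up is open in $\Spec\cA[s]$, and $s$ is a regular
function on it. Its open subset $(s\neq 0)$ is the preimage of
$Y-V(\cI_1)$, and equals $(Y-V(\cI_1))\times\Gm$.

\begin{lemma}\label{destack}
Let $X$ be an $H$-variety and $Z$ a nowhere dense closed $H$-stable
subset. Let $\pi:Y\to X$ be a tower with an action of $H$ that commutes
with $S$ and makes $\pi$ equivariant. Assume that $Y$ is smooth, that
$\pi$ is an $S$-torsor over $X-Z$, and that $\pi^{-1}(Z)$ is a union of
smooth $H\times S$-stable divisors with normal crossings. Then $(X,Z)$
has an $H$-equivariant resolution.
\end{lemma}

\begin{proof}
We use Bergh's destackification theorem, \cite{Be} Theorem 1.2. Let $\cY$
be a smooth algebraic stack of finite type with finite inertia and
diagonalizable stabilizers, endowed with an ordered simple normal
crossing divisor. The theorem provides a sequence of blow-ups with smooth
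centers and of root constructions along boundary components, after which
the coarse space is smooth. The total boundary, including the exceptional
divisors, has a simple normal crossing image in this coarse space. The
sequence is functorial for smooth, stabilizer preserving morphisms.

The action of $S$ on $Y$ is proper, by \cite{MFK} Proposition 0.8. So the
theorem applies to $\cY=[Y/S]$ and the given divisors. Let $\tilde X$ be
the resulting coarse space. Blow-ups induce projective morphisms of coarse
spaces, and root constructions induce isomorphisms. Hence $\tilde X$ is
projective over $Y/S$, and over $X$.

Over $X-Z$, the stack $\cY$ is the smooth scheme $X-Z$, with empty
boundary. By functoriality for $X-Z\to\Spec k$, it is not modified. Thus
the final boundary is the preimage of $Z$. Finally, the action and the
projection $H\times\cY\to\cY$ are smooth and stabilizer preserving, and
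they give the same pullback of each divisor. So the action of $H$ lifts
through the sequence. It descends to $\tilde X$, since coarse spaces
commute with flat base change.
\end{proof}

\section{Borel orbit closures in log homogeneous varieties}

In this section, $G$ is a connected reductive group with a Borel subgroup
$B$. We consider a smooth, projective, irreducible $G$-variety $X$ with a
$G$-stable simple normal crossing divisor $D$, such that the map
$$
\fg\otimes\cO_X\to T_X(-\log D)
$$
is surjective.

\begin{theorem}\label{main}
For every $B$-orbit $O$ in $X$, the pair $(\oO,\oO-O)$ has a
$B$-equivariant resolution.
\end{theorem}

\begin{proof}
The components of $D$ are $G$-stable, and each irreducible component of
an intersection of them is again log homogeneous. Replacing $X$ by the
smallest of these that contains $O$, if there is one, we may assume that
$O\cap D=\emptyset$.

Let $T$ be a maximal torus of $B$. Choose a one-parameter subgroup
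$\lambda$ of $T$ with the same fixed points in $X$ as $T$, and such that
$\fb=\fg_{\geq 0}$ and $\ft=\fg_0$ for the grading by weights of
$\lambda$. The map
$$
(s,b)\mapsto{}^sb=\lambda(s)b\lambda(s)^{-1}
$$
extends to a morphism $\mA^1\times B\to B$, and ${}^0b\in T$. We say that
a function $f$ has {\it degree} $n$ if
$f(\lambda(t)^{-1}y)=t^nf(y)$ identically.

Let $p$ be a fixed point. On any $T$-stable affine neighborhood of $p$,
we can choose eigenfunctions $x_1,\ldots,x_d$ of $T$ that are local
coordinates at $p$, such that $D$ has local equation $x_1\cdots x_m=0$.
Let $a_j$ be the degree of $x_j$. The fiber $E_p$ of $T_X(-\log D)$ at
$p$ has a basis consisting of the $x_j\partial_j$ for $j\leq m$, of
weight $0$, and the $\partial_j$ for $j>m$, of weight $-a_j$. Since
$\fg\to E_p$ is surjective and equivariant,
\begin{equation}\label{onto}
\fb\to(E_p)_{\geq 0}\quad\text{is surjective,}
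\end{equation}
and so is $\ft\to(E_p)_0$. The image of $\ft$ lies in the span of those
$x_j\partial_j$, $j\leq m$, for which $x_j$ is not $T$-invariant. Thus no
$x_j$ is $T$-invariant. So the fixed points are isolated, and all $a_j$
are non-zero.

Let $X_p^+$, resp.~$X_p^-$, be the set of those $y$ such that
$\lambda(t)y$ tends to $p$ as $t\to 0$, resp.~$t\to\infty$. By
\cite{BB1}, the cell $X_p^+$ is smooth, irreducible and locally closed.
It is defined near $p$ by the $x_j$ with $a_j>0$. It is $B$-stable, since
${}^0b$ fixes $p$. By \cite{BB2}, we can number the fixed points
$p_1,p_2,\ldots$ so that all the subsets
$$
U_i=X-(X_{p_1}^+\cup\cdots\cup X_{p_i}^+)
$$
are open. We set $U_0=X$.

\begin{lemma}\label{cells}
If $X_p^+$ is not contained in $D$, then it is transversal to all
intersections of components of $D$, and $X_p^+-D$ is a single $B$-orbit.
\end{lemma}

\begin{proof}
The assumption implies that $a_j<0$ for $j\leq m$. So transversality holds
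at $p$. The logarithmic tangent space of $X_p^+$ at $p$ is
$(E_p)_{\geq 0}$, which is spanned by $\fb$, by (\ref{onto}). Both
properties are open and invariant under $\lambda$, so they hold everywhere
on $X_p^+$. Thus every $B$-orbit in the irreducible variety $X_p^+-D$ is
open.
\end{proof}

We now degenerate the diagonal. Let $\Gamma$ be the closure in
$X\times X\times\mA^1$ of
$$
\{(y,\lambda(s)y,s)~\vert~y\in X,\ s\neq 0\},
$$
with projections $\pi$, $\rho$ and $s$. The group $B\times\Gm$ acts on
$\Gamma$ by
$$
b\cdot(y,z,s)=(by,\,{}^sb\,z,\,s),\qquad
\tau\cdot(y,z,s)=(y,\,\lambda(\tau)z,\,\tau s).
$$
For $i\geq 1$, define
$$
\Gamma_i=\{(y,z,s)\in\Gamma~\vert~z\in U_i,\text{ and }
(y,z)\in X_{p_i}^+\times X_{p_i}^-\text{ if }s=0\}.
$$
This subset is stable under $B\times\Gm$, because ${}^0b\in T$ preserves
$X_{p_i}^-$.

\begin{lemma}\label{step}
The subset $\Gamma_i$ is open in $\Gamma$. Moreover:

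\noindent
(i) The map $\pi:\Gamma_i\to U_{i-1}$ is the weighted blow-up of a
$T$-stable filtration.

\noindent
(ii) The variety $\Gamma_i$ is smooth, and
$\pi^{-1}(D)\cup(s=0)=\rho^{-1}(D)\cup(s=0)$ is a simple normal crossing
divisor in it.

\noindent
(iii) Endow $\Gamma_i$ and $U_i$ with the logarithmic structures defined
by this divisor and by $D$, and $B$ with the trivial one. Then the
morphism
$$
B\times\Gamma_i\to U_i,\quad(b,\gamma)\mapsto b\,\rho(\gamma)
$$
is log smooth.
\end{lemma}

\begin{proof}
Set $p=p_i$. Let $\Omega\subseteq U_{i-1}$ be a $T$-stable affine open
neighborhood of $p$ containing no other fixed point. It contains $X_p^+$
and $X_p^-$. Write $A=k[\Omega]=\bigoplus_{n\in\mZ}A_n$, graded by degree.
Then $X_p^+$ is the zero set of $A_{>0}$, and $X_p^-$ is that of $A_{<0}$.
Let $I_n$ be the ideal generated by $A_{\geq n}$.

The variety $\Gamma_\Omega=\Gamma\cap(\Omega\times\Omega\times\mA^1)$ is
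affine. Its coordinate ring is the subalgebra of $A[s,s^{-1}]$ generated
by $A$, by $s$ and by the functions
$$
\rho^*f=s^{-n}f\qquad(f\in A_n,\ n\in\mZ).
$$
Thus it equals $\bigoplus_{n\in\mZ}I_ns^{-n}$. Where $s=0$, the function
$\pi^*f$ vanishes if $n>0$, and $\rho^*f$ vanishes if $n<0$. Therefore
$$
\Gamma_\Omega\cap(s=0)=\Gamma\cap(X_p^+\times X_p^-\times\{0\})
$$
as sets. It follows that
$\Gamma_i=(\Gamma_\Omega\cup(s\neq 0))\cap\rho^{-1}(U_i)$ is open.

For $n>0$, the zero set of $I_n$ is $X_p^+$, which is closed in $U_{i-1}$.
So the $I_n$ extend to a filtration on $U_{i-1}$, trivial on $U_i$. The
$I_ns^{-n}$ with $n>0$ generate the same ideal of $k[\Gamma_\Omega]$ as
$\rho^*A_{>0}$. Thus the weighted blow-up equals
$\Gamma_\Omega-\rho^{-1}(X_p^+)$ over $\Omega$, and $U_i\times\Gm$ over
$U_i$. This proves (i).

A morphism of log smooth $k$-schemes is log smooth if it is surjective on
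logarithmic tangent spaces, by \cite{Ka1} Proposition 3.12. So, given
(ii), assertion (iii) amounts to the following: for every
$\gamma\in\Gamma_i$, the fiber of $T_X(-\log D)$ at $\rho(\gamma)$ is
spanned by $\fb$ and the image of the logarithmic differential of $\rho$.

This condition and (ii) hold where $s\neq 0$, since $(\rho,s)$ identifies
that part of $\Gamma$ with $X\times\Gm$. Moreover, they are open
conditions on $\Gamma$, invariant under the action of $\Gm^2$ given by
$$
(y,z,s)\mapsto(\lambda(t)y,\,\lambda(t')z,\,t's/t).
$$
Every orbit in $\Gamma_\Omega\cap(s=0)$ has the point $o=(p,p,0)$ in its
closure. So it suffices to check the conditions at $o$.

Set $\tilde x_j=\pi^*x_j$ if $a_j<0$, and $\tilde x_j=\rho^*x_j$ if
$a_j>0$. Each of $\pi^*x_j$ and $\rho^*x_j$ is the product of
$\tilde x_j$ with a non-negative power of $s$. Hence
$s,\tilde x_1,\ldots,\tilde x_d$ generate the maximal ideal of
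$\cO_{\Gamma,o}$. As $\dim\Gamma=d+1$, they are local coordinates at a
smooth point. The divisor in (ii) has equation
$s\tilde x_1\cdots\tilde x_m=0$ there. Finally, if $j>m$ and $a_j>0$, then
the differential of $\rho$ maps $\partial/\partial\tilde x_j$ to
$\partial_j$. These vectors span $(E_p)_{<0}$, and we conclude by
(\ref{onto}).
\end{proof}

Next we compose these correspondences. Let
$$
F_i=\Gamma_1\times_{U_1}\Gamma_2\times_{U_2}\cdots
\times_{U_{i-1}}\Gamma_i,\qquad F_0=X.
$$
This is the scheme of those $(y_0,\ldots,y_i;s_1,\ldots,s_i)$ such that
$(y_{j-1},y_j,s_j)\in\Gamma_j$ for all $j$. The group $B\times\Gm^i$ acts
on $F_i$: the element $(b,\tau)$ acts by
$$
s_j\mapsto\tau_js_j,\qquad
y_j\mapsto\lambda(\tau_1\cdots\tau_j)\ {}^{s_1\cdots s_j}b\ y_j.
$$
By Lemma \ref{step} (i), the scheme $F_i$ is $\Spec^+$ of a
$\Gm^{i-1}$-linearized graded algebra on $F_{i-1}$. So $y_0:F_i\to X$ is a
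tower with torus $\Gm^i$, by Lemma \ref{tower}.

Let $Y_i$ be the same fiber product, taken in the category of fine
saturated logarithmic schemes. Its underlying scheme is finite over $F_i$,
and its logarithmic structure has charts in the Zariski topology.

\begin{lemma}\label{logsmooth}
The morphism $\alpha_i:B\times Y_i\to U_i$, $(b,y)\mapsto b\,y_i$ is log
smooth.
\end{lemma}

\begin{proof}
This is clear for $i=0$; we argue by induction. Write the points of $Y_i$
as pairs $(y',\gamma)$ with $y'\in Y_{i-1}$ and $\gamma\in\Gamma_i$. Since
$\pi:\Gamma_i\to U_{i-1}$ is $B$-equivariant, the morphism
$$
B\times Y_i\to\Gamma_i,\quad(b,y',\gamma)\mapsto b\cdot\gamma
$$
is the base change of $\alpha_{i-1}$ by $\pi$. So it is log smooth. By
Lemma \ref{step} (iii), the morphism
$$
B\times B\times Y_i\to U_i,\quad
(b',b,y',\gamma)\mapsto b'\rho(b\cdot\gamma)=b'\ {}^{s_i}b\ y_i
$$
is log smooth as well. After the change of variable
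$b''=b'\,{}^{s_i}b$, this is the composition of $\alpha_i$ with the
projection that forgets $b$. That projection has a section, so $\alpha_i$
inherits the infinitesimal lifting property.
\end{proof}

In particular, $Y_i$ is log smooth over $k$. Recall from \cite{Ka2} that a
fine saturated log smooth $k$-scheme is normal, and that its logarithmic
structure is trivial on a dense open subset. For $Y_i$, this subset is
$(U_i-D)\times\Gm^i$, via $(y_0,s_1,\ldots,s_i)$. Thus $Y_i$ is the
normalization of the closure of that subset in $F_i$, and the action of
$B\times\Gm^i$ lifts to $Y_i$.

By Lemma \ref{cells}, we have $O=C-D$, where $C=X_{p_{i+1}}^+$ for some
$i\geq 0$. The cell $C$ is closed in $U_i$, and it is log smooth for the
induced logarithmic structure. Let $Y$ be the scheme-theoretic preimage of
$C$ under $y_i:Y_i\to U_i$. Then $B\times Y=\alpha_i^{-1}(C)$, so that $Y$
is log smooth by Lemma \ref{logsmooth}. It is stable under $B\times\Gm^i$,
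and the locus where its logarithmic structure is trivial is
$O\times\Gm^i$. Since this locus is dense, $y_0$ maps $Y$ to $\oO$. So $Y$
is a tower over $\oO$, by Lemma \ref{tower}.

The preimage of $O$ in $Y$ is exactly $O\times\Gm^i$. Indeed, suppose that
$y_0\in O$, and that $j$ is the first index with $s_j=0$. Then $y_{j-1}$
lies both in $O\subseteq U_i$ and in $X_{p_j}^+$, which is impossible.

Finally, by \cite{Ni} \S 5, some log blow-up $Y'\to Y$ is smooth, with
simple normal crossing boundary. It is the normalized blow-up of an ideal
that comes from the fan of $Y$, and it is an isomorphism over
$O\times\Gm^i$. The connected group $B\times\Gm^i$ acts trivially on this
fan. So it acts on $Y'$, preserving each boundary component. By Lemma
\ref{tower}, $Y'$ is a tower over $\oO$. Now Lemma \ref{destack} completes
the proof.
\end{proof}

\begin{corollary}\label{large}
Let $X$ be a normal projective $G\times G$-equivariant embedding of a
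connected reductive group $G$. Then the closure in $X$ of every double
coset $BgB$ has a $B\times B$-equivariant resolution, which is an
isomorphism over $BgB$.
\end{corollary}

\begin{proof}
By \cite{BK} Proposition 6.2.5, $X$ is dominated by a smooth projective
toroidal embedding $X'$ of $G$. By \cite{BK} Proposition 6.2.3, $X'$ is
covered by translates of an open subset
$R_u(B)\times R_u(B^-)\times X''$, where $X''$ is a smooth toric variety
for $T$ and the boundary comes from that of $X''$. Thus $X'$ is log
homogeneous under $G\times G$, and Theorem \ref{main} applies to it.
\end{proof}

\section{Strong resolutions via conical slices}

In this section, $H$ is an algebraic group, not necessarily connected, and
$X$ is an $H$-variety. For $x\in X$, let
$$
d_x:\fh\to T_xX
$$
be the differential of the orbit map, with values in the Zariski tangent
space. A one-parameter subgroup of $H$ is {\it adapted to} $x$ if it fixes
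$x$, its weights in $\ker d_x$ are non-negative, and its weights in
$\coker d_x$ are negative. The point $x$ is {\it conical} if such a
subgroup exists. Note that the adapted one-parameter subgroups of a torus
fixing $x$ are stable under addition.

\begin{theorem}\label{strong}
Let $Z$ be a nowhere dense closed $H$-stable subset of $X$, containing the
singular locus. If every point of $Z$ is conical in $X$, then $(X,Z)$ has
an $H$-equivariant resolution.
\end{theorem}

\begin{proof}
We first study $X$ along the orbit of a conical point $x$. Let $K$ be its
reduced isotropy group.

\begin{lemma}\label{slice}
There exist a one-parameter subgroup $\lambda$ adapted to $x$, and a
$\lambda$-stable locally closed affine subscheme $N=\Spec A$ of $X$
containing $x$, such that:

\noindent
(i) For every $h\in K$, the limit of $\lambda(t)h\lambda(t)^{-1}$ as
$t\to 0$ exists in $K$.

\noindent
(ii) We have $A=\bigoplus_{n\geq 0}A_n$ and $A_0=k$, where $A_n$ consists
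of those $f$ such that $f(\lambda(t)^{-1}z)=t^nf(z)$.

\noindent
(iii) We have $T_xX=T_xN\oplus d_x(\fh)$, and the action map
$a:H\times N\to X$ is smooth.
\end{lemma}

\begin{proof}
Choose an adapted one-parameter subgroup, and a maximal torus of $K$
containing it. Let $M$ be the normalizer of this torus in $K$. The
conjugates of our subgroup under $M$ are adapted, and finite in number.
Their sum $\lambda$ is adapted and centralized by $M$. The Lie algebra of
$K$ is contained in $\ker d_x$, so its weights are non-negative. By
\cite{Sp1} 13.4.2, the limit in (i) exists for all $h\in K^0$. Since
$K=K^0M$, this proves (i).

Let $\Omega$ be a $\lambda$-stable affine open neighborhood of $x$. Choose
homogeneous functions $q_1,\ldots,q_e$ on $\Omega$, vanishing at $x$,
whose differentials restrict to a basis of the dual of $d_x(\fh)$. Let
$N'$ be their zero subscheme, and let $\fm\subset k[N']$ be the ideal of
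$x$. Then $T_xN'\cong\coker d_x$, so that all the $\fm/\fm^j$ are
positively graded. Thus the homogeneous elements of $\fm$ of degree
$\leq 0$ vanish in $\cO_{N',x}$. Their zero subscheme $N$ coincides with
$N'$ near $x$, and satisfies (ii). In particular, $x$ lies in the closure
of every $\lambda$-orbit in $N$.

Consider the morphism of smooth $X$-schemes
$$
\{(h,y)\in H\times X~\vert~h^{-1}y\in\Omega\}\to\mA^e\times X,\quad
(h,y)\mapsto(q(h^{-1}y),y).
$$
Its relative differential at $(1,x)$ is surjective, so it is smooth there.
Its base change to $\{0\}\times X$ is the action map of $H\times N'$. Thus
$a$ is smooth at $(1,x)$. The smooth locus of $a$ is open and stable under
left translation by $H$, and under the maps
$(h,z)\mapsto(h\lambda(t)^{-1},\lambda(t)z)$. So it is all of $H\times N$.
\end{proof}

Set $I_n=A_{\geq n}$, an ideal of $A$. The next lemma is the point where
the sign of the weights in $\ker d_x$ is essential.

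\begin{lemma}\label{glue}
We have $N\cap Hx=\{x\}$. Moreover, there are $H$-stable ideals $\cI_n$ on
the open subset $HN$ of $X$, such that $a^*\cI_n=\cO_H\boxtimes I_n$.
\end{lemma}

\begin{proof}
Let $R=a^{-1}(N)$, with the two morphisms
$$
u,v:R\to N,\qquad u(h,z)=z,\quad v(h,z)=hz.
$$
They are exchanged by the involution $(h,z)\mapsto(h^{-1},hz)$. All these
maps are equivariant for the action of $\Gm$ on $R$ given by
$(\lambda(t)h\lambda(t)^{-1},\lambda(t)z)$. We claim that
\begin{equation}\label{same}
u^{-1}I_n\cdot\cO_R=v^{-1}I_n\cdot\cO_R.
\end{equation}

First consider a fixed point $r$ of $\Gm$. Then $r=(h,x)$, where $h\in K$
commutes with $\lambda$. Right translation by $h$ identifies the tangent
space of $u^{-1}(x)$ at $r$ with $d_x^{-1}(T_xN)=\ker d_x$, equivariantly.
So the cotangent space of this fiber is graded in degrees $\leq 0$. It
follows that each graded algebra $\cO_{R,r}/\fm_r^j$ is generated by
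$u^*A$ and by homogeneous elements of degree $\leq 0$. Hence every element
of degree $\geq n$ of this algebra lies in the ideal generated by
$u^*I_n$. In other words, $u^*I_n$ generates the same ideal as the
elements of degree $\geq n$. By symmetry, so does $v^*I_n$. Since $j$ is
arbitrary, (\ref{same}) holds near $r$.

Take $n=1$ and $r=(1,x)$. We obtain that $hx\in N$ implies $hx=x$, for all
$h$ in a neighborhood of $1$. As the orbit map $H\to Hx$ is open, $x$ is
isolated in $N\cap Hx$. This set is $\lambda$-stable, and all its
$\lambda$-orbits have $x$ in their closure. So it equals $\{x\}$.

For $n>0$, both ideals in (\ref{same}) therefore have zero set
$K\times\{x\}$. The locus where they differ is a closed $\Gm$-stable
subset of $K\times\{x\}$ without fixed points. By Lemma \ref{slice} (i),
it is empty. This proves the claim.

The fiber product $(H\times N)\times_X(H\times N)$ is isomorphic to
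$H\times R$, and its two projections to $N$ become $u$ and $v$. By
(\ref{same}), the ideal $\cO_H\boxtimes I_n$ descends along the smooth
surjective morphism $H\times N\to HN$. The resulting ideal is $H$-stable,
since its pullback is.
\end{proof}

Every orbit in $HN$ other than $Hx$ has $Hx$ in its closure, and hence has
larger dimension. So each orbit of $Z$ is open in the union of the orbits
of $Z$ of the same dimension. Thus $Z$ consists of finitely many orbits.
We number them $O_1,\ldots,O_\ell$ by non-decreasing dimension, and set
$$
U_r=X-(O_1\cup\cdots\cup O_r).
$$
Then $O_{r+1}$ is closed in the open subset $U_r$. The filtration of Lemma
\ref{glue} for $O_{r+1}$ is defined on an open subset of $U_r$, and is
trivial outside $O_{r+1}$. So it extends to a filtration $(\cI_n)$ on
$U_r$. Let $U_r'\to U_r$ be its weighted blow-up.

Consider a scheme $Y$ with morphisms $\pi:Y\to X$ and $s:Y\to\mA^r$, and
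an $H$-stable open subset $U$ of $X$. For a scheme $W$ over $Y$, let
$W^\circ$ be the preimage of $\Gm^r$ in $W$. A {\it chart with values in}
$U$ is a smooth morphism $c:W\to Y$, together with morphisms
$\phi:W\to U$ and $g:W^\circ\to H$, such that
$$
(\phi,s\circ c):W\to U\times\mA^r\text{ is smooth},\qquad
\pi\circ c=g\cdot\phi\text{ on }W^\circ.
$$
We say that $Y$ is {\it modelled on} $U$ if it is covered by the images of
such charts.

\begin{lemma}\label{model}
The weighted blow-up $U_r'$, with its function $s$, is modelled on
$U_{r+1}$.
\end{lemma}

\begin{proof}
The open subset $U_{r+1}\times\Gm$ is a chart, with $g=1$. It remains to
cover the preimage of $HN$. We have an isomorphism
$$
A[s]\to\bigoplus_{n\in\mZ}I_ns^{-n},\qquad
s\mapsto s,\quad f\mapsto fs^{-n}\quad(f\in A_n).
$$
Thus the base change of $U_r'$ under $a$ is
$W=H\times(N-\{x\})\times\mA^1$. Its morphism to $X$ is given on $W^\circ$
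by $(h,z,s)\mapsto h\lambda(s)^{-1}z$. Set
$$
\phi(h,z,s)=hz,\qquad g(h,z,s)=h\lambda(s)^{-1}h^{-1}.
$$
Then $\phi$ takes its values in $U_{r+1}$ by Lemma \ref{glue}, and
$(\phi,s)$ is smooth by Lemma \ref{slice}.
\end{proof}

We now construct towers $\pi:Y_r\to X$ with torus $\Gm^r$ and a compatible
action of $H$, by induction on $r$. They come with $H$-invariant
eigenfunctions $s_1,\ldots,s_r$ of the torus, such that:

\smallskip\noindent
(a) $Y_r$ is modelled on $U_r$;

\noindent
(b) $\pi^{-1}(U_r)=Y_r^\circ$, and $(\pi,s)$ identifies this scheme with
the trivial torsor $U_r\times\Gm^r$.

\smallskip
Start with $Y_0=X$. Given $Y_r$, let $\cJ_n$ be the ideal of the
scheme-theoretic closure of $V(\cI_n)\times\Gm^r$ in $Y_r$. It is stable
under $H\times\Gm^r$. On every chart, we have
\begin{equation}\label{pull}
c^*\cJ_n=\phi^*\cI_n.
\end{equation}
Indeed, this holds on $W^\circ$, since $\cI_n$ is $H$-stable. Moreover,
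$\phi^{-1}V(\cI_n)$ is flat over $\mA^r$, so it is the scheme-theoretic
closure of its intersection with $W^\circ$. And such closures commute with
the flat morphism $c$.

By (\ref{pull}), the $\cJ_n$ form a filtration whose Rees algebra is
finitely generated. Let $Y_{r+1}$ be its weighted blow-up, with new
function $s_{r+1}$. It is a tower by Lemma \ref{tower}. Over $U_r$ it
equals $U_r'\times\Gm^r$, which gives (b). By (\ref{pull}) again,
$$
Y_{r+1}\times_{Y_r}W\cong W\times_{U_r}U_r',
$$
where $W$ maps to $U_r$ by $\phi$. Let $(W',\phi',g')$ be a chart of
$U_r'$ as in Lemma \ref{model}, and set $W''=W\times_{U_r}W'$. The schemes
$W''$ are smooth over $Y_{r+1}$, and cover it. Both morphisms
$$
W''\to W'\times\mA^r\to U_{r+1}\times\mA^{r+1}
$$
are smooth, the first being a base change of $W\to U_r\times\mA^r$. On
$(W'')^\circ$, the morphism to $X$ equals $gg'\cdot\phi'$. So $W''$ is a
chart, which gives (a).

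Finally, $U_\ell=X-Z$ is smooth. By (a), the morphism
$s:Y_\ell\to\mA^\ell$ is smooth. By (b), the preimage of $Z$ is the union
of the divisors $(s_j=0)$. We conclude by Lemma \ref{destack}.
\end{proof}

\medskip

\noindent
{\sl Remark.} Theorem \ref{main} is not a special case of Theorem
\ref{strong}. The closed $B$-orbit in ${\rm SL}(2)/R_u(B)$, for example,
has codimension one and unipotent isotropy groups. So its points are not
conical for $B$.

\section{Wonderful completions and further examples}

In this section, we verify the hypothesis of Theorem \ref{strong} in
several situations. We begin with two permanence properties.

\begin{lemma}\label{permanence}
Let $x$ be a conical point of an $H$-variety $X$.

\noindent
(i) The point $x$ is conical in every locally closed $H$-stable subvariety
containing it.

\noindent
(ii) Assume that ${\rm char}(k)\neq 2$. Let $\theta$ denote compatible
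involutions of $H$ and of $X$, with $\theta(x)=x$. Then $x$ is conical for
the action of $H^\theta$ on $X^\theta$.
\end{lemma}

\begin{proof}
In (i), the kernel of $d_x$ is unchanged, and its cokernel is replaced by
a subspace.

In (ii), $\theta$ stabilizes a maximal torus of the reduced isotropy group
of $x$, by \cite{Ste} Theorem 7.5. By conjugacy of maximal tori, this
torus contains an adapted subgroup $\lambda$. Then $\theta(\lambda)$ is
adapted, and so is $\lambda+\theta(\lambda)$, which takes its values in
$H^\theta$. This group is smooth with Lie algebra $\fh^\theta$. Since
taking $\theta$-invariants is exact, the kernel and cokernel for
$(H^\theta,X^\theta)$ embed into those for $(H,X)$.
\end{proof}

Now let $G$ be adjoint semisimple, with maximal torus $T$ and set of
simple roots $\Delta$. We recall the orbit structure of $\oG$ from
\cite{DS} \S 3 and \cite{B1} \S\S 2--3. For $J\subseteq\Delta$, let
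$\lambda_J$ be the one-parameter subgroup of $T$ that pairs to $0$ with
$J$, and to $1$ with $\Delta-J$. The points
$x_J=\lim_{t\to 0}\lambda_J(t)$ represent the $G\times G$-orbits. Let
$P_J$, resp.~$P_J^-$, be the parabolic subgroup of non-negative,
resp.~non-positive, weights for $\lambda_J$. Let $L_J=P_J\cap P_J^-$, with
center $C_J$. The isotropy group scheme of $x_J$ is smooth, and equals
$$
(R_u(P_J^-)\times R_u(P_J))\cdot(C_J\times C_J)\cdot\diag(L_J).
$$
An element $(t_1,t_2)$ of $C_J\times C_J$ acts on the normal space to the
orbit at $x_J$ with eigenvalues $\alpha(t_1t_2^{-1})$, for
$\alpha\in\Delta-J$.

\begin{proposition}\label{conical}
For any parabolic subgroups $P$ and $Q$ of $G$, every point of $\oG$ is
conical for the action of $P\times Q$.
\end{proposition}

\begin{proof}
Conjugating $P$ and $Q$, we may assume that the point is $x=x_J$. We are
still free to conjugate $P\times Q$ by the isotropy group of $x$. The
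group $P\cap P_J^-$ contains a maximal torus of $G$. So, after conjugating
by $R_u(P_J^-)$, we may assume that $P$ contains a maximal torus of $L_J$.
We do the same for $Q$, using $R_u(P_J)$. Then $P\cap L_J$ and $Q\cap L_J$
are parabolic in $L_J$, and have a maximal torus in common. Conjugating by
$\diag(L_J)$, we may assume that $P$ and $Q$ contain $T$.

Choose one-parameter subgroups $\mu$ and $\nu$ of $T$ whose non-negative
weight spaces in $\fg$ add up to $\fp$ and $\fq$, respectively. The
one-parameter subgroups
$$
\eta=(-\lambda_J,\lambda_J),\qquad\kappa=(\mu+\nu,\mu+\nu)
$$
of $T\times T$ fix $x$. The isotropy Lie algebra of $x$ in $\fg\times\fg$
contains all positive weight spaces of $\eta$, and has no negative weight.
Moreover, $\eta$ has weight $-2$ in the normal space to the orbit. So, for
$d_x:\fp\times\fq\to T_x\oG$, the weights of $\eta$ are non-negative in
the kernel, and non-positive in the cokernel.

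The part of $d_x$ of weight zero for $\eta$ is the map
$$
(\fp\cap\fl_J)\times(\fq\cap\fl_J)\to\fl_J/\fc_J,\quad
(\xi,\xi')\mapsto\xi-\xi'.
$$
The non-zero weights of $\diag(T)$ in its kernel are the roots of $L_J$
that are non-negative on both $\mu$ and $\nu$. The weights in its cokernel
are the roots of $L_J$ that are negative on both. Thus $n\eta+\kappa$ is
adapted to $x$ for all large $n$.
\end{proof}

\begin{theorem}\label{wonderful}
Let $P$ and $Q$ be parabolic subgroups of an adjoint semisimple group $G$.

\noindent
(i) Every $P\times Q$-stable subvariety of $\oG$ has a strong
$P\times Q$-equivariant resolution.

\noindent
(ii) Assume that ${\rm char}(k)\neq 2$, and let $\sigma$ be an involution
of $G$. Then every $P$-stable subvariety of the wonderful symmetric
variety $\overline{G/G^\sigma}$ has a strong $P$-equivariant resolution.

\noindent
(iii) Under the assumptions of (ii), every $G^\sigma$-stable subvariety of
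$G/P$ has a strong $G^\sigma$-equivariant resolution.
\end{theorem}

\begin{proof}
By Theorem \ref{strong} and Lemma \ref{permanence} (i), it suffices to
show that all points of the three ambient varieties are conical. For (i),
this is Proposition \ref{conical}.

For (ii), note that both $\sigma$ and the inverse map extend to $\oG$.
Indeed, they act on the Hilbert scheme of pairs of Borel subgroups,
preserving the orbit closure of the diagonal, and this closure is $\oG$ by
\cite{B1} Theorem 3. So $\theta(g)=\sigma(g)^{-1}$ extends to an
involution of $\oG$. It is compatible with the involution
$(g,h)\mapsto(\sigma(h),\sigma(g))$ of $\sigma(P)\times P$, whose fixed
point subgroup is $\{(\sigma(h),h)\}\cong P$. By \cite{B1} Lemma 8, the
map $gG^\sigma\mapsto\sigma(g)g^{-1}$ extends to a closed embedding of
$\overline{G/G^\sigma}$ into $\oG$. This embedding is $P$-equivariant,
with image in $\oG^\theta$. Now apply Proposition \ref{conical} and Lemma
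\ref{permanence}.

For (iii), let $P'$ be the isotropy group in $G$ of a point of $G/P$.
Compare the action of $G^\sigma$ at this point with that of $P'$ at the
base point of $G/G^\sigma$. In both cases the isotropy group is
$G^\sigma\cap P'$, the kernel is $\fg^\sigma\cap\fp'$, and the cokernel is
$\fg/(\fg^\sigma+\fp')$. The second point is conical by the proof of (ii),
hence so is the first.
\end{proof}

\begin{corollary}\label{family}
Assume that $G$ acts faithfully on $G/P$. Then the universal family of
degenerations of the diagonal of $G/P$ over $\oG$ has a strong
$G\times G$-equivariant resolution. Moreover, each of its fibers has a
strong resolution.
\end{corollary}

\begin{proof}
By \cite{B1} Theorem 3, the family is $(G\times G)\times^{P\times P}\oP$,
and its fibers are reduced. For the first assertion, form the bundle
associated with a strong equivariant resolution of $\oP$. For the second
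one, do the same with $\oP\cap(G\times G)x_J$. This resolves the
restriction of the family to the orbit of $x_J$, equivariantly. Since the
orbit map $G\times G\to(G\times G)x_J$ is smooth, taking the fiber at
$x_J$ yields a strong resolution.
\end{proof}

\medskip

\noindent
{\sl Example 1.} Let $G$ be a connected reductive group satisfying the
standard hypotheses: the characteristic is good, the derived group is
simply connected, and $\fg$ has a non-degenerate invariant bilinear form.
Let $H=G\times\Gm$ act on $\fg$ by conjugation and scaling. For a
nilpotent element $e$, there is a one-parameter subgroup $\tau$ of $G$
whose grading satisfies
$$
e\in\fg_2,\qquad\ker({\rm ad}\,e)\subseteq\fg_{\geq 0},\qquad
[\fg,e]\supseteq\fg_{>0},
$$
see \cite{Ja} \S 5. Then $t\mapsto(\tau(t),t^{-2})$ fixes $e$. Its weights
are non-negative in $\ker d_e$, and at most $-2$ in $\coker d_e$. Thus
every nilpotent orbit closure has a strong $G\times\Gm$-equivariant
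resolution.

\medskip

\noindent
{\sl Example 2.} Let $X$ be the space of representations of a Dynkin
quiver with a given dimension vector, and let $H$ be the base change
group. At a representation $M$, the kernel and cokernel of $d_M$ are
$\Hom(M,M)$ and $\Ext^1(M,M)$. The indecomposable representations can be
numbered so that $\Hom(M_i,M_j)=0$ for $i>j$, and $\Ext^1(M_i,M_j)=0$ for
$i\leq j$, see \cite{Re}. Decompose $M$ into indecomposables, and let
$\lambda(t)$ act by $t^i$ on the summands isomorphic to $M_i$. Then
$\lambda$ has weight $j-i$ on $\Hom(M_i,M_j)$ and on $\Ext^1(M_i,M_j)$, so
it is adapted to $M$. Thus every orbit closure in $X$ has a strong
$H$-equivariant resolution, in all characteristics.

\end{document}
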